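\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\FP}{FP}
\DeclareMathOperator{\F}{F}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\CAT}{CAT}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Free}{\mathbb{F}}
\newcommand{\HF}{\mathbf{H}\mathfrak{F}}

\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Cor}[Lemma]{Corollary}
\newtheorem{Prop}[Lemma]{Proposition}
\newtheorem*{ThmA}{Theorems \ref{thm:selfsimilar}, \ref{thm:Finfty} and \ref{thm:RF}}
\newtheorem*{CorA}{Corollary \ref{cor:examples}}
\newtheorem*{ThmB}{Theorem \ref{thm:embedding}}
\theoremstyle{definition}
\newtheorem{Question}[Lemma]{Question}
\theoremstyle{remark}
\newtheorem{Remark}[Lemma]{Remark}
\numberwithin{equation}{section}

\title[Residually finite groups of type $\F_\infty$]{A residually finite group of type $\F_\infty$ and infinite cohomological dimension}
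\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a torsion-free residually finite group $H$ of type $\F_\infty$ which contains $H\times H$. Thus $H$ has infinite cohomological dimension but contains no copy of Thompson's group $F$. We also construct a residually finite group of type $\F_\infty$ which is not virtually torsion-free, and prove that every countable residually finite group embeds in a residually finite group of type $\FP_\infty$.
\end{abstract}

\maketitle

\section{Introduction}

Thompson's group $F$ showed that a torsion-free group of type $\FP_\infty$ can have infinite cohomological dimension. This was proved by Brown and Geoghegan \cite{BG}, and Brown went on to establish type $\F_\infty$ for $T$ and $V$ as well \cite{Brown87}. Kropholler later explained why such groups are hard to find: a torsion-free group of type $\FP_\infty$ in his class $\HF$ has finite cohomological dimension \cite{Kropholler}. That class contains every countable linear or soluble group.

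Many relatives of Thompson's groups are now known to be of type $\F_\infty$. Among them are the Brin--Thompson groups \cite{FMWZ}, the braided Thompson groups \cite{BFMWZ}, and the quasi-automorphism groups of the binary tree, treated by Nucinkis and St.~John-Green \cite{NSJG} and by Audino, Aydel and Farley \cite{AAF}. Each of these groups contains $F$. Since $[F,F]$ is infinite and simple \cite[Theorem 4.5]{CFP}, none of them is residually finite.

Two questions arise. Must a torsion-free group of type $\F_\infty$ and infinite cohomological dimension contain $F$? Does Kropholler's theorem extend from linear groups to residually finite groups? We answer both in the negative.

\begin{ThmA}
Let $B$ be a residually finite group of type $\F_\infty$, possibly trivial. Then $B$ embeds in an infinite group $H$ such that
\begin{enumerate}
\item $H$ contains a subgroup isomorphic to $H\times H$,
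\item $H$ is of type $\F_\infty$,
\item $H$ is residually finite, and is torsion-free if $B$ is.
\end{enumerate}
\end{ThmA}

\begin{CorA}~
\begin{enumerate}
\item There is a torsion-free residually finite group of type $\F_\infty$ which contains a free abelian group of infinite rank. It has infinite cohomological dimension, does not belong to $\HF$, and does not contain $F$.
\item There is a residually finite group of type $\F_\infty$ which is not virtually torsion-free.
\end{enumerate}
\end{CorA}

We know of no earlier examples of either kind. If finite presentability is not required, the method applies to every countable residually finite group.

\begin{ThmB}
Every countable residually finite group embeds in a residually finite group of type $\FP_\infty$.
\end{ThmB}

The closest earlier results are embedding theorems with no residual finiteness in their conclusion. Leary proved that every countable group embeds in a group of type $\FP_2$ \cite{Leary}. A recent preprint \cite{OpenAI} constructs a group of type $\F_\infty$ containing every finitely presented group. That group contains $F$, so it is not residually finite. We use neither result. We claim no priority for the purely homological Proposition \ref{prop:raise}, whose idea may overlap with \cite{OpenAI}; the contribution here is residual finiteness.

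In Section \ref{sec:E} we embed an arbitrary group $G$ in a group $E(G)$, made by gluing direct powers of $G$ along their factors and diagonals. In Section \ref{sec:presentation} we write down a finite presentation of a group $H$ which is built from $E(H)$ by products and HNN-extensions. In Section \ref{sec:Finfty} we show that $E(G)$ is of type $\FP_{k+1}$ whenever $G$ is of type $\FP_k$, so that $H$ is of type $\F_\infty$ by induction. Section \ref{sec:RF} contains the proof that $H$ is residually finite, and Section \ref{sec:embedding} the embedding theorem. In Section \ref{sec:relationship} we compare $H$ with Thompson's groups.

Several ingredients are borrowed. Playing a diagonal against its factors goes back to the mitotic groups of Baumslag, Dyer and Heller \cite{BDH}. The HNN-extensions in Section \ref{sec:presentation} are a form of Higman's rope trick \cite{Higman}, applied to a small cancellation group in the manner of Rips \cite{Rips}. The induction on length in Section \ref{sec:RF} and the recursively defined generators in Section \ref{sec:embedding} are modelled on Grigorchuk's group \cite{Grigorchuk}. For the residual finiteness of the building blocks we rely on theorems of Wise \cite{Wise04,Wise21} and Agol \cite{Agol}.

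\begin{Remark}[Notation]
We write $\Free(X)$ for the free group on a finite set $X$. A group \emph{marked by $X$} is a quotient of $\Free(X)$. Word length in a marked group is written $|\cdot|$, and quotient maps between marked groups respect the markings. A quotient map is \emph{$\ell$-faithful} if its kernel contains no non-trivial element of length at most $\ell$. Words in a set may involve inverses of its elements.
\end{Remark}

\section{Introducing $E(G)$ and $A(G)$}\label{sec:E}

\subsection{The graph $\Gamma$}

The gluing pattern is a graph which is fixed throughout the paper. Property (3) below is the usual wall structure on a mod $2$ homology cover, as in \cite{AGS}.

\begin{Lemma}\label{lem:graph}
There is a finite connected bipartite graph $\Gamma$, with edges labelled $0$, $1$ and $2$, such that:
\begin{enumerate}
\item Every vertex meets exactly one edge with each label.
\item $\Gamma$ has girth at least $24$.
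\item For every edge $e$ there is a partition of the vertices into two parts such that $e$ joins the two parts, and the midpoints of any two edges joining the parts are at distance at least $24$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Start with two vertices joined by three edges labelled $0,1,2$. Free groups are residually finite, so this graph has a finite connected cover $\Gamma_0$ of girth at least $24$. Let $\Gamma$ be the cover of $\Gamma_0$ corresponding to the kernel of $\pi_1\Gamma_0\to H_1(\Gamma_0;\ZZ/2)$. Then $\Gamma$ is bipartite and satisfies (1) and (2).

Let $W$ be the set of edges of $\Gamma$ with the same image in $\Gamma_0$ as $e$. Every closed path in $\Gamma$ crosses $W$ an even number of times, so $W$ is the set of edges joining the two parts of a partition. A path between the midpoints of distinct edges of $W$ projects to an essential loop in $\Gamma_0$, so has length at least $24$.
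\end{proof}

\subsection{The group $E(G)$}

Fix a vertex $o$ of $\Gamma$ and let $G$ be any group. Put $G_v=G\times G$ for each vertex $v\neq o$, and $G_o=G\times G\times G$. If $e$ is an edge at $v$, let $\iota_e\colon G\to G_v$ be the diagonal embedding if $e$ has label $0$, and the inclusion of the $j^{\text{th}}$ factor if $e$ has label $j\in\{1,2\}$. The images of the three maps $\iota_e$ at a vertex intersect pairwise trivially. Let
\[
\lambda\colon G\longrightarrow G_o,\qquad g\longmapsto(1,1,g)
\]
be the inclusion of the one factor which belongs to no edge.

For a subgraph $\Delta$ of $\Gamma$, let $C_\Delta(G)$ be the quotient of the free product of the $G_v$, $v\in\Delta$, obtained by identifying the two copies of $\iota_e(g)$ for every edge $e$ of $\Delta$ and every $g\in G$. There are no stable letters in this definition.

\begin{Lemma}\label{lem:CAT}
The groups $G_v$ embed in $C_\Delta(G)$. Moreover $C_\Delta(G)$ acts on a complete $\CAT(-1)$ simplicial complex $D_\Delta$, with strict fundamental domain the cone on the barycentric subdivision of $\Delta$. The cone point has trivial stabiliser, the midpoint of $e$ has stabiliser $\iota_e(G)$, and $v$ has stabiliser $G_v$.
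\end{Lemma}

\begin{proof}
These groups form a simple complex of groups over the cone, with direct limit $C_\Delta(G)$. Make each triangle hyperbolic, with angle $\pi/7$ at the cone point, $\pi/2$ at the midpoint of an edge, and $\pi/3$ at a vertex of $\Delta$.

Consider the links in the local developments. At the cone point the link is the subdivision of $\Delta$, of girth at least $48$. At a midpoint it is a complete bipartite graph, of girth at least $4$. At $v$ it is the incidence graph between elements of $G_v$ and cosets of the subgroups $\iota_e(G)$. This has girth at least $6$, because those subgroups intersect pairwise trivially. Hence every cycle in every link has length at least $2\pi$, and the lemma follows from the developability theorem for non-positively curved complexes of groups \cite[Theorem II.12.28]{BH}.
\end{proof}

Define $E(G)$ to be the multiple HNN-extension
\[
E(G)=\big\langle\, C_\Gamma(G),\ t_e\ (e\text{ an edge of }\Gamma)\ \big|\ t_e^{-1}\lambda(g)t_e=\iota_e(g)\text{ for all }g\in G\,\big\rangle .
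\]

\begin{Lemma}\label{lem:E}~
\begin{enumerate}
\item The map $\lambda\colon G\to E(G)$ is injective, and $E(G)$ contains $G\times G$.
\item $E(G)$ is generated by $\lambda(G)$ and the $t_e$, and is normally generated by the $t_e$.
\item $E(G/N)$ is the quotient of $E(G)$ by the normal closure of $\lambda(N)$.
\item If $G$ is finitely presented, or torsion-free, then so is $E(G)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Part (1) follows from Lemma \ref{lem:CAT}. Each factor of each $G_v$ is $\lambda(G)$ or its conjugate by some $t_e$, which gives (3) and the first claim of (2). If the $t_e$ are killed, then the relation $(g,g)=(g,1)(1,g)$ at a vertex $v\neq o$ becomes $\lambda(g)=\lambda(g)^2$. This gives the second claim.

Finite presentability is clear from the definition. A finite subgroup of $E(G)$ is conjugate into $C_\Gamma(G)$, where it fixes a point of $D_\Gamma$. It is therefore conjugate into some $G_v$.
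\end{proof}

We need a space on which $E(G)$ acts. For each edge $e$ choose an endpoint $v(e)\neq o$. Form a graph $\hat\Gamma$ by adding to $\Gamma$ a new edge $\hat e$ from $o$ to $v(e)$, for each $e$. The edge $\hat e$ carries the group $G$, included by $\lambda$ at $o$ and by $\iota_e$ at $v(e)$.

In the Bass--Serre tree of the HNN-extension $E(G)$, replace each vertex by a copy of $D_\Gamma$. Attach the edges corresponding to $t_e$ so that they run from $g\cdot o$ to $gt_e\cdot v(e)$, for $g\in E(G)$. The result is a contractible complex $D(G)$, on which $E(G)$ acts with finitely many orbits of cells. Each cell stabiliser fixes its cell pointwise and is isomorphic to $1$, $G$, $G^2$ or $G^3$.

Removing the open stars of the cone points leaves a graph $Y(G)$, whose vertices are the cosets of the $G_v$ and whose quotient by $E(G)$ is $\hat\Gamma$. Thus $D(G)$ is obtained from $Y(G)$ by attaching a cone to each translate $g\Gamma$, $g\in E(G)$. If $g\neq g'$ then $g\Gamma$ and $g'\Gamma$ do not share two adjacent edges, since the stabilisers of adjacent edges of $\Gamma$ intersect trivially.

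\subsection{The group $A(G)$}

The next construction, a variant of one due to Neumann and Neumann \cite{NN}, bounds the number of generators. Let $G$ be marked by $X=\{x_1,\ldots,x_n\}$, and put
\[
A(G)=E(G)^n\rtimes\langle z\rangle,
\]
where $z$ has infinite order and permutes the factors cyclically. We identify $E(G)$ with the first factor. Let $u=(\lambda(x_1),\ldots,\lambda(x_n))$ and
\[
P=\{u,z\}\cup\{t_e : e\text{ an edge of }\Gamma\}.
\]
As a set of symbols, $P$ does not depend on $X$.

\begin{Lemma}\label{lem:A}
$A(G)$ is generated by $P$. There are a finite set $R_A\subseteq\Free(P)$ and a homomorphism $\xi\colon\Free(X)\to\Free(P)$, both depending only on $X$, such that if $G=\langle X\mid R\rangle$ then
\[
A(G)=\langle P\mid R_A\cup\xi(R)\rangle ,
\]
and $\xi(x)$ represents $\lambda(x)$ for each $x\in X$.
\end{Lemma}

\begin{proof}
The subgroup $\langle P\rangle\cap E(G)^n$ contains the $t_e$ and all cyclic shifts of $u$, so it projects onto the first factor. It therefore contains the normal closure of the $t_e$ in the first factor, which is the whole factor by Lemma \ref{lem:E}(2). Conjugating by $z$ gives $\langle P\rangle=A(G)$.

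The group $A(\Free(X))$ is finitely presented, so it has a finite presentation $\langle P\mid R_A\rangle$. Choose words $\xi(x)$ representing the elements $\lambda(x)$ of this group, and apply Lemma \ref{lem:E}(3).
\end{proof}

\section{A finite presentation for $H$}\label{sec:presentation}

In this section we define $H$ and show that it contains $A(H)$. The difficulty is that a finite set of relators has to imply a second copy of itself. We arrange this with an auxiliary group $K$ and two stable letters. The first copies every relator except those of $K$, and the second copies the relators of $K$.

Fix a residually finite group $B$ of type $\F_\infty$, with a finite generating set $Z_B$. Let $\hat P=\{\hat p:p\in P\}$ be a copy of $P$, and for $r\in\Free(P)$ let $\hat r$ be the corresponding word in $\hat P$. Put
\[
Z=\hat P\sqcup\{a,b\}\sqcup Z_B,\qquad X=Z\sqcup\{s_0,s_1\}.
\]
Let $R_A$ and $\xi$ be given by Lemma \ref{lem:A} for this $X$, and define
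\[
\theta\colon\Free(P)\longrightarrow\Free(X),\qquad p\longmapsto \hat p^{-1}s_0^{-1}\hat p\,s_0 .
\]
Let $R_0\subseteq\Free(X)$ be the finite set of relators expressing
\begin{align}
[k,\theta(p)]&=1 &&\text{for }k\in Z,\ p\in P,\label{rel1}\\
s_0^{-1}ks_0&=k &&\text{for }k\in Z\setminus\hat P,\label{rel2}\\
s_1^{-1}ks_1&=k\,\theta(\xi(k)) &&\text{for }k\in Z.\label{rel3}
\end{align}

Now list the elements of $R_A\cup\xi(R_0)$ as $r_1,\ldots,r_N$, and put
\[
K_1=\langle\,\hat P,a,b\mid \hat r_jw_j,\ 1\le j\le N\,\rangle,\qquad
w_j=ab^{jM+1}ab^{jM+2}\cdots ab^{(j+1)M}.
\]
Pieces have length $O(M)$ and relators have length at least $M^2$. Fix $M$ large enough that the presentation satisfies $C'(1/6)$. No relator is a proper power, so $K_1$ is torsion-free, hyperbolic and of type $\F$. It acts properly and cocompactly on a $\CAT(0)$ cube complex \cite{Wise04}, and so is residually finite by Agol's theorem \cite{Agol}.

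Let $K=K_1\times B$. Choose a finite presentation $\langle Z\mid R_K\rangle$ of $K$ in which $R_K$ contains the words $\hat r_jw_j$, and define
\[
H=\langle X\mid R_0\cup R_K\rangle .
\]

Given any group $J$ and homomorphisms $\psi_0,\psi_1\colon K\to J$, we write
\[
\Lambda(J)=\big\langle\, K\times J,\ s_0,s_1\ \big|\ s_j^{-1}(k,1)s_j=(k,\psi_j(k))\text{ for }k\in K,\ j=0,1\,\big\rangle .
\]
This is a multiple HNN-extension of $K\times J$, with associated subgroups isomorphic to $K$. Killing $J$, $s_0$ and $s_1$ gives a retraction $\Lambda(J)\to K$.

Let $Q$ be a quotient of $H$, marked by $X$. Define $\psi_0\colon K\to A(Q)$ by sending $\hat p$ to $p$ and the other elements of $Z$ to $1$. This is well defined because each $r_j$ is trivial in $A(Q)$, by Lemma \ref{lem:A}. Define $\psi_1\colon K\to A(Q)$ to be the natural map $K\to Q$ followed by $\lambda$. With these homomorphisms, put
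\[
\Phi(Q)=\Lambda(A(Q)).
\]
In $\Phi(Q)$ the word $\theta(p)$ represents $p$. Hence $\Phi(Q)$ is marked by $X$, and is a quotient of $\Phi(H)$.

\begin{Theorem}\label{thm:selfsimilar}
The identity on $X$ induces an isomorphism $H\cong\Phi(H)$. In particular $H$ contains $B$, $\ZZ$ and $H\times H$.
\end{Theorem}

\begin{proof}
The relators $R_0\cup R_K$ hold in $\Phi(H)$, so there is a homomorphism $H\to\Phi(H)$. We construct its inverse.

Work in $H$, where $Z$ commutes with the image of $\theta$ by \eqref{rel1}. Conjugation by $s_0$ sends $\hat p$ to $\hat p\,\theta(p)$ and fixes $a$ and $b$. Therefore
\[
1=s_0^{-1}(\hat r_jw_j)s_0=\hat r_jw_j\,\theta(r_j)=\theta(r_j),
\]
and $\theta$ kills $R_A\cup\xi(R_0)$. Similarly, for $\rho\in R_K$, relation \eqref{rel3} gives
\[
1=s_1^{-1}\rho s_1=\rho\,\theta(\xi(\rho))=\theta(\xi(\rho)).
\]
By Lemma \ref{lem:A}, $\theta$ induces a homomorphism $A(H)\to H$. Its image commutes with that of $K$, so we obtain $K\times A(H)\to H$. This extends to $\Phi(H)$ by the definition of $\theta$ and relations \eqref{rel2} and \eqref{rel3}. Both maps fix $X$, so they are mutually inverse.

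The last statement holds because $\Phi(H)$ contains $K\times A(H)$.
\end{proof}

\section{Type $\F_\infty$}\label{sec:Finfty}

In this section we show that passing from $G$ to $E(G)$ gains one degree of finiteness. The idea is that the first obstruction to finiteness is additive on direct products. It therefore behaves like a flow on $\Gamma$ with a single source $\lambda$ and no sink, and so it vanishes at the source.

We use the Bieri--Eckmann criterion \cite[Theorem 1.3, Proposition 2.3]{Bieri} in the following form, where $k\ge1$.
\begin{enumerate}
\item[(a)] If $L$ is of type $\FP_k$ then $H_q(L;-)$ commutes with direct products for $q<k$. In particular it vanishes on products of free modules for $0<q<k$.
\item[(b)] If $L$ is finitely generated and $H_q(L;\prod_I\ZZ L)=0$ for $0<q\le k$ and every set $I$, then $L$ is of type $\FP_{k+1}$.
\end{enumerate}

Fix $k\geq 1$ and sets $I$ and $S$. For a group $L$ put
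\[
\mathcal M(L)=\prod_I\bigoplus_S\ZZ L,\qquad \Omega(L)=H_k(L;\mathcal M(L)).
\]
Then $\Omega$ is a functor from groups to abelian groups, and $\Omega(1)=0$.

\begin{Lemma}\label{lem:additive}
If $L_1$ and $L_2$ are of type $\FP_k$, then the projections induce an isomorphism $\Omega(L_1\times L_2)\to\Omega(L_1)\oplus\Omega(L_2)$. Its inverse is induced by the inclusions of the factors.
\end{Lemma}

\begin{proof}
The inclusions give a right inverse, so it suffices to prove injectivity. Put $L=L_1\times L_2$. By (a) we have $H_0(L_1;\mathcal M(L))=\mathcal M(L_2)$, and $H_q(L_1;\mathcal M(L))=0$ for $0<q<k$. The Lyndon--Hochschild--Serre spectral sequence then gives an exact sequence
\[
H_k(L_1;\mathcal M(L))_{L_2}\longrightarrow\Omega(L)\longrightarrow\Omega(L_2).
\]

Let $y_1,\ldots,y_m$ generate $L_2$. The sequence $(\ZZ L_2)^m\to\ZZ L_2\to\ZZ\to0$, with first map $(c_j)\mapsto\sum(y_j-1)c_j$, is split exact over $\ZZ$. Tensoring with $\ZZ L_1$ gives a split exact sequence of $L_1$-modules
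\[
(\ZZ L)^m\longrightarrow\ZZ L\longrightarrow\ZZ L_1\longrightarrow0 .
\]
It remains exact under the additive functor $H_k(L_1;\prod_I\bigoplus_S-)$. Hence the composite
\[
H_k(L_1;\mathcal M(L))_{L_2}\longrightarrow\Omega(L)\longrightarrow\Omega(L_1)
\]
is an isomorphism. An element of $\Omega(L)$ killed by both projections is therefore zero.
\end{proof}

\begin{Prop}\label{prop:raise}
If $G$ is of type $\FP_k$, where $k\ge1$, then $E(G)$ is of type $\FP_{k+1}$.
\end{Prop}

\begin{proof}
Write $E=E(G)$, which is finitely generated, and let $U=\prod_I\ZZ E$. The action on the contractible complex $D(G)$ gives a spectral sequence \cite[VII.7]{BrownBook} with first page
\[
\bigoplus_{\sigma}H_q(E_\sigma;U)\ \Longrightarrow\ H_{p+q}(E;U),
\]
where $\sigma$ runs over representatives of the finitely many orbits of $p$-cells. Every stabiliser $E_\sigma$ is of type $\FP_k$. By (a), the rows $0<q<k$ vanish, and the row $q=0$ is a product of copies of the cellular chain complex of $D(G)$, so it is exact in positive degrees. Thus $H_q(E;U)=0$ for $0<q<k$, and $H_k(E;U)$ is generated by the images of the groups $H_k(G_v;U)$. By (b), it remains to show that these images are zero.

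Take $S$ to be the underlying set of $E$. Let $\varepsilon\colon\mathcal M(E)\to U$ be the map which, in each factor, sends the basis element indexed by $g$ to $g$. For an injective homomorphism $f\colon L\to E$ put
\[
f_*=\varepsilon_*\circ\Omega(f)\colon\Omega(L)\longrightarrow H_k(E;U).
\]
Since $\ZZ E$ is a free $L$-module, the coefficient map $\mathcal M(L)\to U$ is a split surjection of $L$-modules. So the image of $f_*$ equals the image of $H_k(f(L);U)$.

Let $e_0,e_1,e_2$ be the edges at a vertex $v$, indexed by their labels. Lemma \ref{lem:additive} gives
\[
(\iota_{e_0})_*-(\iota_{e_1})_*-(\iota_{e_2})_*=
\begin{cases}\lambda_*&\text{if }v=o,\\ 0&\text{otherwise.}\end{cases}
\]
Sum this equation over each of the two classes of the bipartition of $\Gamma$. Every edge has one endpoint in each class, so the two sums have the same left-hand side. Hence $\lambda_*=0$.

Conjugate subgroups have the same image in $H_k(E;U)$, and each $\iota_e(G)$ is conjugate to $\lambda(G)$. So $(\iota_e)_*=0$ for all $e$. By Lemma \ref{lem:additive}, $\Omega(G_v)$ is generated by the images of $\Omega(G)$ under the inclusions of the factors. Therefore $H_k(G_v;U)$ has zero image for every $v$.
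\end{proof}

\begin{Theorem}\label{thm:Finfty}
$H$ is of type $\F_\infty$.
\end{Theorem}

\begin{proof}
The group $H$ is finitely presented, so it suffices to prove type $\FP_k$ for all $k$. This holds for $k=1$. Suppose $H$ is of type $\FP_k$. Then $E(H)$ is of type $\FP_{k+1}$, and so is $K\times A(H)$, because the property is closed under extensions \cite[Proposition 2.7]{Bieri}. By Theorem \ref{thm:selfsimilar}, $H$ is obtained from this group by two HNN-extensions along copies of $K$, which is of type $\F_\infty$. So $H$ is of type $\FP_{k+1}$ \cite[Proposition 2.13]{Bieri}.
\end{proof}

\section{Residual finiteness}\label{sec:RF}

In this section we approximate $H$ by its quotients $1,\Phi(1),\Phi(\Phi(1)),\ldots$. We show that each of these is residually finite, and that each application of $\Phi$ improves faithfulness by one. The gain is only additive, so we cannot afford to lose a constant factor in passing from $G$ to $E(G)$.

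\subsection{Short relations in $E(G)$}

The first lemma is a version of Greendlinger's lemma.

\begin{Lemma}\label{lem:Greendlinger}
Let $Q$ be a group, and let $\gamma$ be a closed edge path of positive length in $Y(Q)$ with no backtracking, except possibly at its base point. Then $\gamma$ has a subpath $\mu$ of length at least $20$ which lies in a translate $q\Gamma$, and whose endpoints are joined in $q\Gamma$ by a path of length at most $4$.
\end{Lemma}

\begin{proof}
Take a reduced van Kampen diagram for $\gamma$ in the simply connected complex $D(Q)$. Each triangle has exactly one vertex mapping to a cone point, and all such vertices are interior. Merge the triangles around each such vertex into a single face. As the diagram is reduced, the boundary of each face is an immersed cycle in a subdivided translate of $\Gamma$, so it has at least $48$ half-edges. For the same reason, the faces on the two sides of an interior half-edge correspond to different cone points.

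Different translates do not share two adjacent edges. So each interior arc, meaning a maximal path of interior half-edges whose inner vertices have degree two, has at most two half-edges. The merged diagram therefore satisfies $C(6)$.

If the diagram is a single face, take $\mu=\gamma$. Otherwise, by \cite[Theorem 9.4]{MW}, its boundary contains two subpaths with disjoint interiors, each of which is either a spur or the outer path of a face whose remaining boundary consists of at most three interior arcs. One of the two does not have the base point in its interior. It is not a spur, since $\gamma$ does not backtrack there. So it is a subpath of $\gamma$ covering all but at most six half-edges of a face. Deleting at most one half-edge from each end gives $\mu$.
\end{proof}

\begin{Prop}\label{prop:faithful}
Let $G$ be marked by $X$ and let $G\to Q$ be $\ell$-faithful. Let $w$ be a word in $\lambda(X)$ and the $t_e$, having at most $\ell$ letters from $\lambda(X)^{\pm1}$. If $w$ is trivial in $E(Q)$, then it is trivial in $E(G)$.
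\end{Prop}

\begin{proof}
We denote images over $Q$ by bars. Let $\|\cdot\|$ be the word length on $G_v$ with respect to the elements $\iota_e(x)$, for $x\in X$ and $e$ an edge of $\Gamma$ at $v$, together with the $\lambda(x)$ if $v=o$. Every coordinate of $g\in G_v$ has length at most $\|g\|$. Consequently
\begin{equation}\label{eq:vertex}
\text{if }g\in G_v,\ \|g\|\le\ell\text{ and }\bar g=1,\text{ then }g=1.
\end{equation}

A \emph{chain} is a sequence $(g_0,f_1,g_1,\ldots,f_m,g_m)$, where $f_1\cdots f_m$ is a closed edge path in $\hat\Gamma$ and each $g_i$ lies in the group of the corresponding vertex. Its \emph{weight} is $\sum\|g_i\|$. Its \emph{value} is the product of its terms in $E(G)$, where an edge of $\Gamma$ is read as $1$ and $\hat e^{\pm1}$ is read as $t_e^{\pm1}$. The word $w$ is the value of a chain of weight at most $\ell$. We prove, by induction on $m$, that a chain of weight at most $\ell$ whose value is trivial in $E(Q)$ has trivial value.

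The case $m=0$ is \eqref{eq:vertex}. Let $m>0$. After a cyclic permutation, which conjugates the value and does not increase the weight, we may assume that $g_m=1$ and that $\|g_0\|$ is maximal among the $\|g_i\|$. Then $\|g_i\|\le\ell/2$ for $i>0$. As in Bass--Serre theory, the chain determines a closed edge path $\gamma$ of length $m$ in $Y(Q)$.

\emph{Case 1: $\gamma$ backtracks at its $i^{\text{th}}$ vertex, for some $0<i<m$.} Then $f_{i+1}$ is the reverse of $f_i$, and $\bar g_i$ lies in the edge group of $f_i$. Membership of an edge group is expressed by equations saying that a coordinate is trivial or that two coordinates are equal. For $g_i$ these equations have length at most $2\|g_i\|\le\ell$, so they hold in $G$. Thus $g_i$ is the image of an element $h$ of the edge group $G$, and $|h|\le\|g_i\|$. Delete $f_i,g_i,f_{i+1}$, and replace $g_{i-1}$ and $g_{i+1}$ by the single term $g_{i-1}h'g_{i+1}$, where $h'$ is the image of $h$ at the other end of $f_i$. This preserves the value, does not increase the weight, and reduces $m$.

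\emph{Case 2: there is no such backtracking.} Let $\mu\subseteq q\Gamma$ be given by Lemma \ref{lem:Greendlinger}. It corresponds to a segment
\[
e_0,h_1,e_1,\ldots,h_r,e_r
\]
of the chain, where $r\ge19$, the $e_i$ are edges of $\Gamma$, and consecutive edges have different labels. Let $p_i\in E(Q)$ be the product of the terms of the chain which precede $e_i$. Since $p_ie_i=qe_i$, we have $p_i=q\,\iota_{e_i}(\bar\alpha_i)$ for some $\bar\alpha_i\in Q$. Hence
\begin{equation}\label{eq:spokes}
\iota_{e_{i-1}}(\bar\alpha_{i-1})\,\bar h_i=\iota_{e_i}(\bar\alpha_i)\qquad(1\le i\le r).
\end{equation}
Choose lifts $\alpha_i\in G$ with $|\alpha_i|=|\bar\alpha_i|$. We claim that
\begin{equation}\label{eq:bounds}
|\alpha_i|\le\|h_{i+1}\|+\|h_{i+2}\|\quad(i\le r-2),\qquad
|\alpha_i|\le\|h_{i-1}\|+\|h_i\|\quad(i\ge2).
\end{equation}
If $e_{i+1}$ has label $j\in\{1,2\}$, then coordinate $3-j$ of equation \eqref{eq:spokes} for $i+1$ gives $|\alpha_i|\le\|h_{i+1}\|$. If $e_{i+1}$ has label $0$, then the coordinate given by the label of $e_i$ shows that $|\alpha_i|\le\|h_{i+1}\|+|\alpha_{i+1}|$. In that case $e_{i+2}$ has non-zero label, so $|\alpha_{i+1}|\le\|h_{i+2}\|$. This proves the first inequality, and the second is symmetric.

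For $3\le i\le r-2$, the bounds \eqref{eq:bounds} give
\[
\big\|\iota_{e_{i-1}}(\alpha_{i-1})\,h_i\,\iota_{e_i}(\alpha_i)^{-1}\big\|\le\sum_{j=i-2}^{i+2}\|h_j\|\le\ell .
\]
By \eqref{eq:vertex}, equation \eqref{eq:spokes} therefore holds over $G$ for these $i$. Multiplying, we find that in $E(G)$
\[
h_3h_4\cdots h_{r-2}=\iota_{e_2}(\alpha_2)^{-1}\,\iota_{e_{r-2}}(\alpha_{r-2}).
\]

The path $e_3\cdots e_{r-3}$ has at least $14$ edges, whereas its endpoints are joined in $\Gamma$ by a path $\nu$ with at most $3+4+3=10$ edges. Replace the segment $h_3,e_3,\ldots,e_{r-3},h_{r-2}$ by $\nu$, with $\iota_{e_2}(\alpha_2)^{-1}$ at its first vertex, $\iota_{e_{r-2}}(\alpha_{r-2})$ at its last, and trivial elements elsewhere. This preserves the value and reduces $m$. It does not increase the weight, since \eqref{eq:bounds} gives
\[
|\alpha_2|+|\alpha_{r-2}|\le\|h_3\|+\|h_4\|+\|h_{r-3}\|+\|h_{r-2}\|. \qedhere
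\]
\end{proof}

\begin{Cor}\label{cor:faithful}
Let $G\to Q$ be $\ell$-faithful. A word of length at most $\ell$ in $P\cup\lambda(X)$ which is trivial in $A(Q)$ is trivial in $A(G)$.
\end{Cor}

\begin{proof}
The exponent sum of $z$ is zero, so the word represents an element of $E(G)^n$. Each letter contributes at most one letter from $\lambda(X)^{\pm1}$ to each coordinate. Apply Proposition \ref{prop:faithful} to the coordinates.
\end{proof}

\subsection{The group $E(G)$ is residually finite}

We use Wise's quasiconvex hierarchy theorem in the following form.

\begin{Theorem}[{\cite[Theorem 13.3]{Wise21}, see also \cite{AGM}}]\label{thm:Wise}
Let $\mathcal Q$ be the smallest class containing the finite groups, and containing every hyperbolic group which is an amalgamated product or HNN-extension of groups in $\mathcal Q$ over a quasiconvex subgroup. Every group in $\mathcal Q$ is virtually special, and hence residually finite.
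\end{Theorem}

\begin{Prop}\label{prop:ERF}
If $G$ is finitely generated and residually finite, then so are $E(G)$ and $A(G)$.
\end{Prop}

\begin{proof}
The group $A(G)$ has $E(G)^n\times\ZZ$ as a subgroup of finite index, so it suffices to treat $E(G)$. Since $G$ has $\ell$-faithful finite quotients for every $\ell$, Proposition \ref{prop:faithful} allows us to assume that $G$ is finite.

Then $C_\Delta(G)$ acts properly and cocompactly on $D_\Delta$, so it is hyperbolic. We show that $C_\Delta(G)\in\mathcal Q$ by induction on the number of vertices of $\Delta$. If $\Delta$ has no edges, the group is a free product of finite groups. Otherwise apply Lemma \ref{lem:graph}(3) to an edge of $\Delta$. This divides $\Delta$ into two smaller subgraphs $\Delta'$ and $\Delta''$ and a set $W$ of edges between them. Let $L$ be the free product of copies of $G$ indexed by $W$. By definition, $C_\Delta(G)$ is the pushout of
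\[
C_{\Delta'}(G)\longleftarrow L\longrightarrow C_{\Delta''}(G).
\]

Regard $L$ as the fundamental group of a star of groups with trivial group at the centre. Its Bass--Serre tree maps equivariantly to $D_\Delta$, with the centre going to the cone point and the other vertices of the star going to the midpoints of the edges in $W$. At a cone point, distinct edges of the tree are at distance at least $\pi$ in the link, by Lemma \ref{lem:graph}(3). At a midpoint they are at distance exactly $\pi$. So the map sends geodesics to local geodesics, and is an isometric embedding because $D_\Delta$ is $\CAT(-1)$.

It follows that $L$ embeds in $C_\Delta(G)$ as a quasiconvex subgroup. In particular the pushout is an amalgamated product, and $C_\Delta(G)\in\mathcal Q$. Finally, $E(G)$ is obtained from $C_\Gamma(G)$ by HNN-extensions over finite subgroups, so it lies in $\mathcal Q$ too. Now apply Theorem \ref{thm:Wise}.
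\end{proof}

\subsection{The group $H$ is residually finite}

We return to the notation of Section \ref{sec:presentation}.

\begin{Lemma}\label{lem:Britton}
Let $\psi_0,\psi_1\colon K\to J$ be homomorphisms and put $\Sigma=\psi_0(Z)\cup\psi_1(Z)$. Let $\bar J$ be a quotient of $J$ such that every word of length at most $\ell$ in $\Sigma$ which is trivial in $\bar J$ is trivial in $J$. If a word in $X$ has at most $\ell$ letters from $Z^{\pm1}$ and is trivial in $\Lambda(\bar J)$, then it is trivial in $\Lambda(J)$.
\end{Lemma}

\begin{proof}
We prove the conclusion, by induction on $m$, for all expressions
\[
(k_0,\alpha_0)\,s_{j_1}^{\pm1}\,(k_1,\alpha_1)\cdots s_{j_m}^{\pm1}\,(k_m,\alpha_m)
\]
in which $k_i$ is a word of length $\ell_i$ in $Z$, $\alpha_i$ is a word of length at most $\ell_i$ in $\Sigma$, and $\sum\ell_i\le\ell$. The case $m=0$ is the hypothesis. If $m>0$, Britton's lemma in $\Lambda(\bar J)$ provides a subexpression of one of two kinds.

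The first kind is $s_j^{-1}(k_i,\alpha_i)s_j$ with $\alpha_i=1$ in $\bar J$. Then $\alpha_i=1$ in $J$, and we replace the subexpression by $(k_i,\psi_j(k_i))$.

The second kind is $s_j(k_i,\alpha_i)s_j^{-1}$ with $\alpha_i=\psi_j(k_i)$ in $\bar J$. The retraction onto $K$ shows that $k_0\cdots k_m=1$ in $K$. So $k_i$ is equal in $K$ to a word of length at most $\ell-\ell_i$, and $\alpha_i\psi_j(k_i)^{-1}$ is represented by a word of length at most $\ell$ in $\Sigma$. Hence $\alpha_i=\psi_j(k_i)$ in $J$, and we replace the subexpression by $(k_i,1)$.

In either case, merging with the neighbouring terms gives an expression of the same form, for the same element of $\Lambda(J)$, with smaller $m$.
\end{proof}

\begin{Lemma}\label{lem:Phi}
Let $Q$ be a quotient of $H$, and regard $\Phi(Q)$ as a quotient of $\Phi(H)=H$.
\begin{enumerate}
\item If $H\to Q$ is $\ell$-faithful then $H\to\Phi(Q)$ is $(\ell+1)$-faithful.
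\item If $Q$ is residually finite then so is $\Phi(Q)$.
\item If $Q$ and $B$ are torsion-free then so is $\Phi(Q)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For (1), let $w$ be a word of length at most $\ell+1$ in $X$ which is trivial in $\Phi(Q)$. If $w$ involves neither $s_0$ nor $s_1$, then it is trivial in $K$, and hence in $H$. Otherwise it has at most $\ell$ letters from $Z^{\pm1}$. Here $\Sigma\subseteq P\cup\lambda(X)\cup\{1\}$, so by Corollary \ref{cor:faithful} we may apply Lemma \ref{lem:Britton} to $A(H)\to A(Q)$. Thus $w$ is trivial in $\Phi(H)=H$.

For (2), the group $A(Q)$ is residually finite by Proposition \ref{prop:ERF}. By Lemma \ref{lem:Britton}, every non-trivial element of $\Phi(Q)$ survives in $\Lambda(J)$ for some finite quotient $J$ of $A(Q)$. For such $J$, let $K_0$ be the intersection of the kernels of the two maps $K\to J$. It is normal of finite index in $K$ and is centralised by $J$, $s_0$ and $s_1$, so it is normal in $\Lambda(J)$. The quotient $\Lambda(J)/K_0$ is a multiple HNN-extension of a finite group, and so is virtually free. The retraction onto $K$ is injective on $K_0$. Hence $\Lambda(J)$ embeds in the residually finite group $K\times\Lambda(J)/K_0$.

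Part (3) follows from Lemma \ref{lem:E}(4), as extensions and HNN-extensions of torsion-free groups are torsion-free.
\end{proof}

\begin{Theorem}\label{thm:RF}
$H$ is residually finite, and is torsion-free if $B$ is.
\end{Theorem}

\begin{proof}
Let $Q_0=1$ and $Q_{m+1}=\Phi(Q_m)$. By Lemma \ref{lem:Phi}(1) the map $H\to Q_m$ is $m$-faithful, so $H$ embeds in $\prod_mQ_m$. By Lemma \ref{lem:Phi}(2) and (3), every $Q_m$ is residually finite, and is torsion-free if $B$ is.
\end{proof}

\begin{Cor}\label{cor:examples}~
\begin{enumerate}
\item There is a torsion-free residually finite group of type $\F_\infty$ which contains a free abelian group of infinite rank. It has infinite cohomological dimension, does not belong to $\HF$, and does not contain $F$.
\item There is a residually finite group of type $\F_\infty$ which is not virtually torsion-free.
\end{enumerate}
\end{Cor}

\begin{proof}
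Iterating the embedding of $H\times H$ shows that $H$ contains an infinite direct sum of copies of $H$, and hence of $\ZZ\times B$. For (1) take $B=1$. Then $H\notin\HF$ by Kropholler's theorem, and $H$ does not contain $F$ because $F$ is not residually finite. For (2) take $B=\ZZ/2$. Then $H$ has an infinite torsion subgroup, which meets every subgroup of finite index non-trivially.
\end{proof}

\section{Embedding residually finite groups}\label{sec:embedding}

Lemma \ref{lem:E} and Propositions \ref{prop:raise} and \ref{prop:ERF} give the following by iterating $E$.

\begin{Cor}\label{cor:Fk}
For every $k$, every finitely presented residually finite group embeds in a residually finite group of type $\F_k$.
\end{Cor}

To reach $\FP_\infty$ we iterate infinitely often, using $A$ to keep the number of generators fixed.

\begin{Theorem}\label{thm:embedding}
Every countable residually finite group embeds in a residually finite group of type $\FP_\infty$.
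\end{Theorem}

\begin{proof}
Every countable residually finite group embeds in a finitely generated one, by a theorem of Wilson \cite{Wilson}. So let $B$ be residually finite with finite generating set $Z_B$. Choose finite quotients $B_0,B_1,\ldots$ such that every non-trivial element of $B$ survives in one of them.

Let $Z_B'=\{y':y\in Z_B\}$ be a copy of $Z_B$, and now put $X=\hat P\sqcup Z_B\sqcup Z_B'$. For a group $Q$ marked by $X$, let $\Psi_i(Q)=B_i\times A(Q)$, marked by
\[
\hat p\longmapsto(1,p),\qquad y'\longmapsto(y,1),\qquad y\longmapsto(y,\lambda(y)).
\]
These elements generate, by Lemma \ref{lem:A}. By Corollary \ref{cor:faithful}, if $G\to Q$ is $\ell$-faithful then so is $\Psi_i(G)\to\Psi_i(Q)$.

For $m\ge i$ define $G_{i,m}$ by $G_{m,m}=1$ and $G_{i,m}=\Psi_i(G_{i+1,m})$ for $i<m$. Each $G_{i,m}$ is a quotient of $G_{i,m+1}$, and is residually finite by Proposition \ref{prop:ERF}. Hence the marked group
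\[
G_i=\Free(X)\Big/\bigcap_{m\ge i}\Ker\big(\Free(X)\to G_{i,m}\big)
\]
is residually finite.

For each $\ell$, the map $G_{i+1}\to G_{i+1,m}$ is $\ell$-faithful for all large $m$, and therefore so is $\Psi_i(G_{i+1})\to G_{i,m}$. Thus a word is trivial in $\Psi_i(G_{i+1})$ exactly when it is trivial in every $G_{i,m}$. In other words,
\[
G_i\cong B_i\times A(G_{i+1}).
\]
All the $G_i$ are of type $\FP_1$. If all are of type $\FP_k$, then this isomorphism and Proposition \ref{prop:raise} show that all are of type $\FP_{k+1}$. So $G_0$ is of type $\FP_\infty$.

Finally, since $\lambda$ is injective, a word in $Z_B$ is trivial in $\Psi_i(Q)$ if and only if it is trivial in both $B_i$ and $Q$. It is therefore trivial in $G_0$ if and only if it is trivial in every $B_i$, that is, in $B$. So $Z_B$ generates a copy of $B$ in $G_0$.
\end{proof}

\begin{Question}
Does every finitely presented residually finite group embed in a residually finite group of type $\F_\infty$?
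\end{Question}

\section{Relationship with Thompson's groups}\label{sec:relationship}

Like $H$, the group $F$ contains its own square. In $F$, and in the group $QF$ of \cite{NSJG}, the passage to a smaller copy of the group is realised by conjugation, which makes these groups ascending HNN-extensions of themselves. The next observation shows that this mechanism is unavailable in a residually finite group.

\begin{Prop}
Let $L$ be a subgroup of a residually finite group $G$. Suppose $L$ contains commuting subgroups $L_1$ and $L_2$, where $L_1$ is conjugate to $L$ in $G$. Then $L_2$ is central in $L$.
\end{Prop}

\begin{proof}
In a finite quotient of $G$, the images of $L_1$ and $L$ have the same order, so they coincide. Hence $[L,L_2]$ dies in every finite quotient of $G$.
\end{proof}

So the ascending HNN-extension of $H$ along the inclusion of a factor of $H\times H$ is not residually finite, although $H$ is. Our examples do share with Thompson's groups the presence of large abelian subgroups, and the method depends on direct products. It says nothing about the following.

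\begin{Question}
Is there a torsion-free group of type $\F_\infty$ and infinite cohomological dimension which contains no free abelian group of infinite rank?
\end{Question}

\end{document}
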